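\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\D{\mathcal D}
\newcommand\ch{\mathcal C}
\newcommand\G{\mathcal G}
\newcommand\K{\mathcal K}
\newcommand\W{\mathcal W}
\newcommand\bE{\mathbf E}
\newcommand\stab{\operatorname{Stab}}
\newcommand\conf{\operatorname{C}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\rad{\operatorname{rad}}
\newcommand\tr{\operatorname{tr}}
\newcommand\ord{\operatorname{ord}}
\newcommand\Sp{\operatorname{Sp}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\numberwithin{equation}{section}

\newtheorem{thmIntro}{Theorem}
\newtheorem{corIntro}[thmIntro]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
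\newtheorem{exm}[prop]{Example}

\title[Complete Frobenius manifolds and stability conditions]{Complete Frobenius manifolds\\ and spaces of stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A semisimple Frobenius manifold continues meromorphically to the universal cover of the configuration space. We call it complete if the continuation has no singularities, and we determine all the integer Stokes matrices of complete Frobenius manifolds. In dimension at least three the indecomposable ones come from Hurwitz spaces of genus zero or one, from their analogues of type $D$, from the finite, affine and elliptic root systems of type $E$, and from one sporadic example of dimension six.

We then show that a Frobenius structure on a space of stability conditions, whose periods are the central charges and which is asymptotic to an exceptional collection, is always complete, with Stokes matrix the Euler form. So it can exist only for the Euler forms in this list, even if poles and finitely many branches are allowed.
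\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Spaces of stability conditions and semisimple Frobenius manifolds are both assembled from chambers related by mutations. Bridgeland \cite{bridgeland} and Takahashi \cite{takahashi} proposed an explanation: a space of stability conditions should itself be a Frobenius manifold, whose periods are the central charges. This is known for quivers of type $A$ and affine type $A$ \cite{bqs,hkk}, and further cases are studied in \cite{iost,nst}. Barbieri, Stoppa and Sutherland \cite{bss} approached the problem one chamber at a time. They attached germs of Frobenius manifolds to certain hearts, and showed in examples that mutation continues these germs analytically over the configuration space.

In general such a continuation acquires singularities. Our aim is to show that they obstruct the existence of a global Frobenius structure, and to find all the Euler forms for which this obstruction can vanish. There are two steps.\\

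\noindent $(A)$ We call a semisimple Frobenius manifold \emph{complete} if it continues to a Frobenius structure on the whole universal cover of the configuration space of $n$ points in $\C$. For $n\le2$ this is automatic, and for $n=3$ it is a condition on a solution of Painlev\'e VI. We decide which integer Stokes matrices admit a complete Frobenius manifold, with no assumption on the remaining monodromy data.

Let $S$ be a unipotent upper triangular integer matrix. Its \emph{blocks} are the components of the graph whose edges are the pairs $i<j$ with $S_{ij}\ne0$, and $S$ is \emph{indecomposable} if it has one block. If $S$ is indecomposable and $S+S^T$ is positive semidefinite, then $S+S^T$ is the Gram matrix of a tuple of roots $(\alpha_1,\dots,\alpha_n)$ generating an irreducible simply laced root system $R$. We regard tuples up to the Hurwitz moves
\[
(\dots,\alpha,\beta,\dots)\mapsto(\dots,\beta-(\alpha,\beta)\alpha,\alpha,\dots),
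\]
changes of sign and automorphisms of $R$. If $R$ is $A_{k-1}$ or $D_k$, with roots $\pm e_a\pm e_b$, the reflections in the $\alpha_i$ are signed transpositions. They define a degree $k$ cover $f\colon C\to\PP^1$ with $n$ simple finite branch points. In type $D$ they also define a double cover $\tilde C\to C$, branched at some of the poles of $f$.

\begin{thmIntro}\label{thmList}
An indecomposable unipotent upper triangular integer matrix $S$ of size $n\ge3$ is the Stokes matrix of a complete semisimple Frobenius manifold if and only if $S+S^T$ is positive semidefinite and its tuple of roots is equivalent to one of the following.
\begin{enumerate}
\item[(i)] $R=A_{k-1}$, and $C$ has genus $0$ or $1$.
\item[(ii)] $R=D_k$ with $k\ge4$, $C$ has genus $0$, and $\tilde C\to C$ has two or four branch points.
\item[(iii)] $R=E_6,E_7$ or $E_8$, and the tuple is either a system of simple roots or $(t,t,\text{arms})$. Here $t$ is the centre of a star-shaped diagram with arms of $p-1,q-1,r-1$ vertices, and $(p,q,r)$ is one of
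\[
(2,3,3),\ (2,3,4),\ (2,3,5),\ (3,3,3),\ (2,4,4),\ (2,3,6).
\]
\item[(iv)] $R=D_4$, and the tuple is
\[
(e_1-e_2,\ e_1+e_2,\ e_1-e_3,\ e_2-e_4,\ e_2-e_4,\ e_2-e_4).
\]
\end{enumerate}
\end{thmIntro}

\noindent $(B)$ Let $\D$ be a $\C$-linear triangulated category of finite type with a full exceptional collection, and let $M$ be a component of $\stab(\D)$. A \emph{compatible Frobenius structure} on $M$ is a Frobenius structure on a finite unramified cover of $M\setminus\Sigma$, for some proper closed analytic subset $\Sigma$, with the following properties.
\begin{enumerate}
\item[(F1)] Each central charge $f=Z(\alpha)$ is an exponential period: $e(f)=f$ and $\nabla df(\xi,\xi')=df(\xi\circ\xi')$. Here $e$ is the unit field and $\nabla$ is the Levi-Civita connection.
\item[(F2)] Some real trajectory of the Euler field is asymptotic to a full exceptional collection $(E_1,\dots,E_n)$. That is, it exists for all positive times, the $E_j$ are eventually semistable, and the phase differences $\phi(E_{j+1})-\phi(E_j)$ tend to $+\infty$. We ask that on this trajectory the canonical coordinates have distinct real parts and distinct imaginary parts.
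\end{enumerate}
Condition (F2) is the behaviour predicted for semisimple quantum cohomology by Halpern-Leistner \cite{hl}; see \cite{krz} for Grassmannians and quadrics.

\begin{thmIntro}\label{thmStab}
A compatible Frobenius structure is complete. Its Stokes matrix is $(\chi(E_i,E_j))$, and analytic continuation corresponds to mutation of the exceptional collection. In particular, if this matrix is indecomposable and $n\ge3$, it appears in Theorem \ref{thmList}.
\end{thmIntro}

\begin{corIntro}\label{corIntro}
There is no compatible Frobenius structure for the derived category of a smooth projective variety of dimension at least two, or of a connected wild acyclic quiver with at least three vertices.
\end{corIntro}

The list is much more restrictive than positivity of the Euler form. For example, it excludes the positive definite forms attached to the Carter diagrams $E_k(a_i)$. Theorem \ref{thmList} classifies Stokes matrices, not the individual Frobenius manifolds which share one. We do not prove that every entry is realised on a space of stability conditions, and we do not treat the twisted periods relevant to Calabi--Yau categories.

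The closest earlier classification is Hertling's theorem that polynomial semisimple Frobenius manifolds with positive degrees come from finite Coxeter groups \cite{hertling}. For $n=3$, Guzzetti \cite{guzzettiPoles} found poles accumulating at a critical point, and Eremenko, Gabrielov and Hinkkanen \cite{egh} classified the solutions of Painlev\'e VI which omit all four special values. Our proofs borrow the gluing description of tau functions \cite{gl}, the form of Jimbo's asymptotics \cite{jimbo}, Hertling's variance identity \cite{hertling} and Macr\`i's stability conditions \cite{macri}. Results on finite braid orbits close to Lemma \ref{lemBounded} appear in \cite{stefanov}.

\medskip

\noindent\textbf{Plan of the paper.} Section \ref{secBackground} fixes conventions. In Section \ref{secPositivity} we show that completeness forces $S+S^T$ to be positive semidefinite. Section \ref{secCollisions} studies collisions of canonical coordinates, and Section \ref{secObstructions} derives three obstructions from them. The Frobenius manifolds in the list are constructed in Section \ref{secExamples}. Theorem \ref{thmList} is proved in Section \ref{secTuples}, and Theorem \ref{thmStab} and Corollary \ref{corIntro} in Section \ref{secStab}.

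\section{Semisimple Frobenius manifolds and their periods}\label{secBackground}

We recall what we need from \cite[Lecture 3]{dubrovin} and \cite[Lectures 4, 5]{dubrovinP}.

\subsection{Canonical coordinates}
Let $X$ be the universal cover of
\[
\conf_n=\{u\in\C^n: u_i\ne u_j\text{ for }i\ne j\}.
\]
In canonical coordinates a semisimple Frobenius manifold has metric $\sum\psi_i^2du_i^2$. It is the same thing as a vector $\psi$ of nowhere vanishing functions, invariant under translations and homogeneous of a common degree $\mu$, such that
\begin{equation}\label{eqDE}
\partial_j\psi_i=\gamma_{ij}\psi_j,\qquad \partial_k\gamma_{ij}=\gamma_{ik}\gamma_{kj},\qquad\gamma_{ij}=\gamma_{ji}
\end{equation}
for distinct $i,j,k$. Put $U=\operatorname{diag}(u_i)$ and $V_{ij}=(u_j-u_i)\gamma_{ij}$. Let $P_i$ be the $i$th coordinate projector, and let $V_i$ be the skew-symmetric matrix supported on the $i$th row and column with $(V_i)_{ji}=\gamma_{ij}$. Then
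\begin{equation}\label{eqIso}
\partial_i\psi=V_i\psi,\qquad\partial_iV=[V_i,V],\qquad V\psi=\mu\psi.
\end{equation}
We will often use the identity
\begin{equation}\label{eqSquare}
\gamma_{ij}^2=\partial_i\log\psi_j\cdot\partial_j\log\psi_i.
\end{equation}
The exponential periods are the functions $\psi^TY$ with $\partial_iY=(P_i+V_i)Y$. They form an $n$-dimensional vector space $H$ and give local coordinates. By the theorem of Malgrange and Miwa, $\psi$ and the periods extend meromorphically to $X$.

\begin{definition}
Let $\Theta\subset X$ be the union of the divisors of zeros and poles of the $\psi_i$. The Frobenius manifold is \emph{complete} if $\Theta=\emptyset$.
\end{definition}

\subsection{Stokes matrices}
A \emph{chamber} $\ch\subset X$ is a component of the locus where the $\Im u_i$ are distinct. We number the coordinates so that $\Im u_1<\dots<\Im u_n$ on $\ch$. There is a basis $y_1,\dots,y_n$ of $H$ with
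\begin{equation}\label{eqAsymp}
y_j(\zeta u)=\zeta^{\mu}e^{\zeta u_j}\big(\psi_j(u)+O(1/\zeta)\big),\qquad\zeta\to\infty,\quad|\arg\zeta|\le\pi/2,
\end{equation}
locally uniformly for $u\in\ch\setminus\Theta$. The pairing $Y(e^{\pi i}u)^TY'(u)$ is a bilinear form on $H$. Its Gram matrix in this basis is the unipotent upper triangular \emph{Stokes matrix} $S$. On crossing the wall $\Im u_j=\Im u_{j+1}$, the pair $(y_j,y_{j+1})$ is replaced by
\begin{equation}\label{eqMutation}
(y_{j+1}-S_{j,j+1}y_j,\ y_j)\qquad\text{or}\qquad(y_{j+1},\ y_j-S_{j,j+1}y_{j+1}),
\end{equation}
according as $\Re u_j<\Re u_{j+1}$ or $\Re u_j>\Re u_{j+1}$; see also \cite[Section 2]{ggi}. Any subset of the basis can be moved to consecutive positions by mutating only the other vectors. We write $(\ ,\ )$ for the symmetrised form, with matrix $G=S+S^T$, and $\rad$ for its radical.

\subsection{The Fuchsian system}
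For $0<\theta<1$ consider the integrable system
\begin{equation}\label{eqFuchs}
(U-\lambda)\partial_\lambda\varphi=(V+\theta)\varphi,\qquad
\partial_i\varphi=\Big(V_i+\frac{P_i(V+\theta)}{\lambda-u_i}\Big)\varphi.
\end{equation}
A chamber determines solutions $\varphi_j=(u_j-\lambda)^{-\theta}(e_j+O(\lambda-u_j))$, defined off the horizontal cuts to the right of the $u_i$. The monodromy $T_j$ around $u_j$ is such that $1-T_j$ has image $\C\varphi_j$. Laplace transform relates $\varphi_j$ to $y_j$, with the following consequences \cite{bjl,guzzettiStokes}. The $\varphi_j$ obey \eqref{eqMutation}, their monodromy depends only on $S$ and $\theta$, and they form a basis if $V+\theta$ has no integer eigenvalue.

Except in Lemma \ref{lemRegular} we take $\theta=1/2$. The solutions then carry the constant nondegenerate form $(\varphi,\varphi')=2\varphi^T(U-\lambda)\varphi'$, and
\begin{equation}\label{eqG}
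(\varphi_i,\varphi_j)=G_{ij},\qquad T_i\varphi=\varphi-(\varphi_i,\varphi)\varphi_i.
\end{equation}
The $\varphi_j$ may now be dependent. We denote by $N\subset\rad$ the kernel of the map $y_j\mapsto\varphi_j$. It does not depend on the chamber.

\section{Positivity}\label{secPositivity}

We first show that a Stokes multiplier outside $[-2,2]$ produces singularities. Let $\mathcal R$ be the ring of holomorphic functions $f(x,\eta)$, defined for small $x\ne0$ and all $\eta\in\C^*$, which for each $A>0$ are bounded by a power of $1/|x|$ on the region $|x|^A\le|\eta|\le|x|^{-A}$.

\begin{lem}\label{lemNewton}
Let $f\in\mathcal R$ and $a\in\C\setminus\R$. If $f(e^s,e^{as})$ has no zeros for $\Re s\ll0$, then $f=f_k(x)\eta^k$ for some $k$.
\end{lem}
\begin{proof}
Write $f=\sum f_k(x)\eta^k$. By Cauchy's estimates the $f_k$ are meromorphic at $0$ and $\ord f_k/|k|\to\infty$. Suppose that two of them are nonzero. Then for some $r\in\Q$ the minimum $m$ of $\ord f_k+kr$ is attained at least twice. As $x\to0$, the function $x^{-m}f(x,cx^r)$ converges locally uniformly in $c\in\C^*$ to a Laurent polynomial $\ell(c)$, which has a root $c_0\ne0$.

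Put $s_l=(\log c_0+2\pi il)/(a-r)$. Since $a\notin\R$, we have $\Re s_l\to-\infty$ as $l$ tends to one of $\pm\infty$. The values of $e^{-ms}f(e^s,e^{as})$ at $s=s_l+h$ converge to $\ell(c_0e^{(a-r)h})$. Hurwitz's theorem now gives zeros.
\end{proof}

\begin{prop}\label{propTwist}
Suppose that the Frobenius manifold is complete and that $S_{j,j+1}\notin[-2,2]$ in some chamber. Then $\{j,j+1\}$ is a block of $S$.
\end{prop}
\begin{proof}
Write $S_{j,j+1}^2-2=2\cos2\pi a$, so that $a\notin\R$. Denote the indices $j,j+1$ by $-,+$. Put $u_\pm=\pm x$, with $x=e^s$ and $\Re s<-2$. Fix the other coordinates $u_k$, with $|\Im u_k|>2$, and a base point $s_0$.

\emph{Step 1: a factorisation.} Consider the system in a variable $\xi$ with simple poles at $\xi=\pm1$ and residues
\[
\frac12\begin{pmatrix}a-1&\pm(1-a)\\ \pm a&-a\end{pmatrix}\oplus0.
\]
The residues have rank one and trace $-1/2$, and their sum is $B=\operatorname{diag}(a-1,-a,0,\dots,0)$. There is a fundamental solution $\Phi^0=\Lambda(\xi)\xi^B$, with $\Lambda$ holomorphic and invertible for $1<|\xi|\le\infty$. Its monodromies are two reflections whose product has nontrivial eigenvalues $e^{\pm2\pi ia}$. Such a pair is unique up to conjugacy. Hence \eqref{eqFuchs} has a fundamental solution $\Phi$ for which
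\[
O_+(\lambda,s)=\Phi(\lambda,s)\Phi^0(\lambda/x)^{-1}
\]
is single valued on $|\lambda|<2$. It is holomorphic and invertible there, because the local exponents agree and are nonresonant.

By the second equation in \eqref{eqFuchs}, the matrix $O_-(\lambda,s)=\Phi(\lambda,s)\Phi(\lambda,s_0)^{-1}$ is holomorphic and invertible for $1/2<|\lambda|\le\infty$. On the unit circle we have $\Phi(\lambda,s_0)=F(\lambda)\lambda^B$ with $F$ single valued. Setting $\eta=e^{as}$ we find
\begin{equation}\label{eqFactor}
O_-^{-1}O_+=FL,\qquad L=\operatorname{diag}(\eta/x,1/\eta,1,\dots,1)\,\Lambda(\lambda/x)^{-1}.
\end{equation}
So the row vectors $p=\psi^TO_-$ and $q=\psi^TO_+$ satisfy $q=pFL$, and $p(\infty)=\psi(s_0)^T$ by \eqref{eqIso}. Comparing the leading terms of the solutions $\varphi_i$ gives
\begin{equation}\label{eqRecover}
\psi_k=p(u_k)e_k,\qquad\psi_\pm=x^{1/2}q(\pm x)v_\pm,
\end{equation}
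with constant vectors $v_\pm$.

\emph{Step 2: the determinant.} Now regard $x$ and $\eta$ in $L$ as independent. Let $\Pi_-$ be the projection onto the space $\mathcal H_-$ of square integrable row vectors with only negative Fourier modes, and put $\Pi_+=1-\Pi_-$. On $\mathcal H_-$ consider
\[
\mathcal Th=\Pi_-(hFL)L^{-1}=\Pi_-(hF)+\Pi_-\big(\Pi_+(hF)L\big)L^{-1}.
\]
By \eqref{eqFactor}, $\mathcal T$ is invertible at the points $(e^s,e^{as})$. There $h=p-p(\infty)$ solves $\mathcal Th=-\Pi_-(p(\infty)FL)L^{-1}$.

On the region $|x|^A\le|\eta|\le|x|^{-A}$, the coefficient of $\lambda^{-m}$ in $L^{\pm1}$ is $O(|x|^{-A-1}|2x|^m)$. Thus the second summand of $\mathcal T$ is within $O(|x|^{-2A-2}|2x|^m)$ of an operator of rank at most $nm$. The first summand is a fixed Fredholm operator of index zero, so it differs from an invertible operator $Q$ by one of finite rank. Therefore $Q^{-1}\mathcal T-1$ is a holomorphic trace class family. If $\sigma_l$ are its singular values, $\prod(1+\sigma_l)$ is bounded on each such region by a power of $1/|x|$.

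This product bounds both $\delta=\det(Q^{-1}\mathcal T)$ and the norm of the holomorphic family $\delta\mathcal T^{-1}Q$ \cite[Chapters IV, V]{gk}. By \eqref{eqRecover}, the functions $\delta$, $\delta\psi_k$ and $\delta x^{-1/2}\psi_\pm$ of $s$ are restrictions of elements of $\mathcal R$.

\emph{Step 3: periodicity.} By completeness none of these functions vanishes. Lemma \ref{lemNewton} gives $\psi_i(s+2\pi i)=c_i\psi_i(s)$ with $c_i\in\pm e^{2\pi ia\Z}$. By continuity the $c_i$ do not depend on the $u_k$. So $V_{il}$ is multiplied by $c_i/c_l$, and also by $c_l/c_i$. Hence $V$, and with it the Stokes matrix, is unchanged by $s\mapsto s+4\pi i$.

By \eqref{eqMutation} this move fixes the $y_k$, and it acts on the span of $y_\pm$ with eigenvalues $e^{\pm4\pi ia}\ne1$. The restriction of $(y_k,\cdot\,)$ to that span is invariant, so it vanishes.
\end{proof}

\begin{lem}\label{lemBounded}
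If all the mutations of an integer Stokes matrix $S$ have entries in $[-2,2]$, then $G$ is positive semidefinite.
\end{lem}
\begin{proof}
The hypothesis passes to principal submatrices, so take a counterexample of minimal size. Its proper principal submatrices are positive semidefinite. Deleting an index in the support of a radical vector does not change the form induced on $H/\rad$. So $G$ is nondegenerate, of signature $(n-1,1)$.

If $S_{12}=\pm2$ for some mutated basis, put $\delta=y_1\mp y_2$. Further mutations produce all the $y_1+m\delta$, $m\in\Z$, up to sign. Boundedness forces $\delta\in\rad$, which is impossible. So all the off-diagonal entries are $0$ or $\pm1$, and the sixth power of each elementary braid fixes every mutated basis.

The operator $c=-S^{-1}S^T$ has characteristic polynomial $\det(tS+S^T)$, which is negative at $t=1$. So it has an eigenvalue $\nu>1$. The eigenspace is isotropic, hence a line $\R v$. This line is preserved by every isometry of the form $S$, because these commute with $c$.

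For a basis $\beta$ let $h(\beta)$ be the logarithm of the norm of the coordinate vector of $v$. For a braid $b$, the number $h(b\beta)-h(\beta)$ depends only on $b$ and the Gram matrix of $\beta$. Summing over the finitely many Gram matrices gives a homomorphism from the braid group to $\R$. It vanishes on the sixth powers of the generators, so it is zero. But the full twist acts on every basis as $c^{\pm1}$, up to signs, so its image is a nonzero multiple of $\log\nu$.
\end{proof}

Mutations preserve the decomposition into blocks, so we obtain the following.

\begin{cor}\label{corPositive}
If a complete Frobenius manifold has an integer Stokes matrix, then $G$ is positive semidefinite on each block of size at least three.
\end{cor}

\section{Collisions of canonical coordinates}\label{secCollisions}

In this section $\psi$ is complete, $S$ is an indecomposable integer matrix, and $G$ is positive semidefinite. Only finitely many Stokes matrices occur. So the deck transformations of $X\to\conf_n$ which preserve the Stokes matrix of one, hence every, chamber form a subgroup $\Gamma$ of finite index. An element $g\in\Gamma$ defines an isometry $\rho(g)$ of $H$, taking the basis of $\ch$ to that of $g\ch$. The pullback $g^*\psi$ is a complete solution with the same Stokes matrices, and its kernel is $\rho(g)^{-1}N$.

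\begin{lem}\label{lemRegular}
We can write $\psi_i=\tau_i/\tau_0$, where $\tau_0,\dots,\tau_n$ are nowhere vanishing sections of the pullback of an algebraic line bundle on $X/\Gamma$. They lie in a finite-dimensional $\Gamma$-invariant space $\W$ of sections of moderate growth. The action of $g$ on $\W$ depends only on $\rho(g)$, and is unipotent if $\rho(g)$ is.
\end{lem}
\begin{proof}
Choose $\theta$ so that the $\varphi_j$ form a fundamental matrix $\Phi$. Matching the bases attached to $\ch$ and $g\ch$, we descend the local system of solutions of \eqref{eqFuchs} to the complement of the divisors $\lambda=u_i,\infty$ in $X/\Gamma\times\PP^1$. At large $\lambda$ its monodromy along $X/\Gamma$ is $\rho$.

Fix $k\gg0$. Let $\mathcal F_u$ be the space of multivalued row vectors $I(\lambda)$, with the same monodromy as $\Phi(\lambda,u)$, which are $O((\lambda-u_j)^{-\theta})$ at $u_j$ and $O(\lambda^k)$ at infinity. For such $I$ the vector $I\Phi^{-1}$ is polynomial. By Deligne's theory \cite{deligne} the $\mathcal F_u$ form an algebraic vector bundle on $X/\Gamma$, the direct image of a logarithmic extension, and its algebraic sections have moderate growth.

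Let $\mathcal J$ be the space of germs at infinity with the same monodromy and growth, modulo those for which $I\Phi^{-1}$ vanishes at infinity. The matrix $\Phi(\lambda,u)\Phi(\lambda,u')^{-1}$ is holomorphic at infinity, where it is orthogonal and takes $\psi(u')$ to $\psi(u)$. So $\mathcal J$ and the class of $\psi^T\Phi$ in $\mathcal J$ are independent of $u\in X$. The restriction map $\mathcal F_u\to\mathcal J$ is bijective for every $u$: its inverse is given by the polynomial part of $I\Phi^{-1}$. In algebraic frames its entries have moderate growth, and they transform through the action of $\rho(g)$ on finite jets at infinity.

Finally, $\psi_j$ is the leading coefficient at $u_j$ of the $j$th entry of $\psi^T\Phi$. The lemma follows from Cramer's rule, with $\tau_0$ the determinant of the restriction map.
\end{proof}

Consider a cluster $u_i=c+xv_i$, $i\in I$, of consecutive coordinates, with $x=e^s$. A turn of $x$ acts on the span of the $y_i$, $i\in I$, by the product of their reflections or its inverse, up to sign. This is quasi-unipotent. So each $f\in\W$ is a finite sum of terms $x^as^k$, $a\in\Q$, with holomorphic coefficients. If $f$ has no zeros, then
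\begin{equation}\label{eqLeading}
f=x^as^k(f_0+o(1))\qquad(\Re s\to-\infty,\ \Im s\text{ bounded}),
\end{equation}
where $f_0$ is a function of the other variables. It has no zeros, by Hurwitz's theorem. We call $a$ the \emph{order} of $f$. The $\psi_i$ have leading terms of the same form.

\begin{lem}\label{lemCluster}
Suppose that, as $x\to0$, the block of $V$ indexed by $I$ converges to $V'$, the complementary block is bounded, and the mixed entries are $o(x^{-1/2})$. Then \eqref{eqG} attaches to $(V',v)$ the matrix $(G_{ij})_{i,j\in I}$.
\end{lem}
\begin{proof}
Put $\lambda=c+x\xi$ and multiply the components of $\varphi$ indexed by $I$ by $x^{1/2}$. The first equation in \eqref{eqFuchs} converges to the direct sum of the system for $V'$ and a trivial system. The $\varphi_i$, $i\in I$, converge to the normalised solutions of the first summand, and so do their pairings.
\end{proof}

A \emph{subtuple} of a tuple of roots is a subsequence of an equivalent tuple. A tuple is \emph{complete} if it belongs to a complete Frobenius manifold.

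\begin{prop}\label{propHeredity}
An indecomposable subtuple of a complete indecomposable tuple is complete.
\end{prop}
\begin{proof}
Move the subtuple to the front. Hurwitz moves among the other roots make every longer initial segment indecomposable. So it suffices to remove the last root, assuming that the others form an indecomposable tuple.

Put $u_i=xv_i$ for $i<n$, fix $u_n$, and let $f_i(v)$ be the leading coefficient of $\psi_i$. It is homogeneous. It is also translation invariant, since $\sum_{j<n}\partial_{v_j}\log\psi_i=-x\partial_n\log\psi_i\to0$. By \eqref{eqSquare}, for $i,j<n$ the entry $V_{ij}$ converges to a function $V'_{ij}(v)$. Hence $u_n\partial_nV_{ij}=-\partial_sV_{ij}\to0$, which by \eqref{eqDE} means that $xV_{in}V_{jn}\to0$ for $i\ne j$. Also $\sum_iV_{in}^2$ is bounded, because $\tr V^2$ is constant. Together these facts give $V_{in}=o(x^{-1/2})$.

By Lemma \ref{lemCluster}, $V'$ has the required Stokes matrix. In particular it is not block diagonal. If $V'_{ij}\not\equiv0$, the identity $x\gamma_{ij}=(\psi_i/\psi_j)\partial_{v_j}\log\psi_i$ shows that $\psi_i/\psi_j$ does not tend to zero, and the same holds with $i,j$ exchanged. So $\psi_1,\dots,\psi_{n-1}$ have the same factor $x^as^k$. Their leading coefficients are a nowhere vanishing solution of \eqref{eqDE} with matrix $V'$.
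\end{proof}

Next let two adjacent coordinates collide. To lighten notation we call them $u_1=c-x$ and $u_2=c+x$, and we use $k,l$ for the other indices. Assume $S_{12}\in\{0,\pm1\}$. The sixth power of the half twist then fixes the basis. So $\psi$ and $V$ have Puiseux expansions in $x$, without logarithms.

\begin{definition}\label{defSplit}
The pair $(y_1,y_2)$ \emph{splits} if $S_{12}=0$ and there is an involution $\iota$ of $H$, preserving $(\ ,\ )$ and $N$, such that $\iota y_1=y_2$ and $\iota y_k=\pm y_k$ for all the other indices $k$.
\end{definition}

\begin{prop}\label{propPair}
Let $n\ge3$ and put $m=|S_{12}|/6$. As $x\to0$ we have $V_{12}^2\to-m^2$, the entries $V_{1k},V_{2k}$ are $O(x^{-m})$, and the $V_{kl}$ are bounded. Unless the pair splits, $\psi_1$ and $\psi_2$ have order $-m$ and all the $\psi_k$ have order $0$.
\end{prop}
\begin{proof}
Put $T=T_1T_2$. By \eqref{eqG},
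\begin{equation}\label{eqQ}
(\varphi_k,(1-T)\varphi_k)=G_{1k}^2+G_{2k}^2-G_{12}G_{1k}G_{2k}.
\end{equation}
Since $S$ is indecomposable and $|G_{12}|<2$, this is nonzero for some $k$.

\emph{Step 1: the exponent.} By \eqref{eqSquare} the $V_{kl}$ are bounded, the upper left $2\times2$ block of $V$ tends to a constant matrix $B$, and the mixed $2\times(n-2)$ block $v$ is $O(x^{-1/2})$. Equation \eqref{eqIso} gives $x\partial_xv=Bv+o(|v|)$. So if $v$ has leading term $x^{-m'}v_0$, then $Bv_0=-m'v_0$, and $m'\le1/2$.

If $v$ tended to zero, each $\varphi_k$ would converge to a solution which is single valued around $c$, contradicting \eqref{eqQ}. So $m'\ge0$. If $m'=1/2$, the columns of $v_0$ are isotropic. Then some $\partial_kV_{12}=2x\gamma_{1k}\gamma_{2k}$ does not tend to zero, although $B$ is constant. Thus $0\le m'<1/2$. Lemma \ref{lemCluster} now gives $G_{12}^2=4\sin^2\pi m'$, so $m'=m$.

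\emph{Step 2: the limit.} Extend $B$ by zero and apply the orthogonal gauge transformation $x^{-B}$. In the new frame the equations for $x\partial_x$ in \eqref{eqIso} and \eqref{eqFuchs} have coefficients $O(x^{1-2m})$. So $V$, $\psi$ and the solutions $\varphi$ converge, nonzero solutions have nonzero limits, and $U$ converges to $U^0=\operatorname{diag}(c,c,u_k)$.

Let $V^0$ be the limit of $V$, and let $w_k\in\C^2$ be the columns of its mixed block. Let $(p,(f_k))$ be the limit of $\psi$, with $p\in\C^2$. Writing $d_k=u_k-c$, the equations \eqref{eqDE} and $V\psi=\mu\psi$ become
\begin{gather*}
\partial_lf_k=\gamma_{kl}f_l,\qquad d_k\partial_kp=f_kw_k,\qquad d_k\partial_cf_k=w_k\cdot p,\\
d_kd_l\partial_c\gamma_{kl}=w_k\cdot w_l,\qquad(\mu-B)p=\sum f_kw_k.
\end{gather*}

The $w_k$ cannot all lie in one isotropic line $\ell\subset\C^2$. Otherwise $U^0$ and $V^0$ would preserve $\ell\subset\ell^\perp\subset\C^n$, and the system on $\ell^\perp/\ell$ would be regular at $c$. Then $\varphi_k$ would take values in $\ell^\perp$ and $(1-T)\varphi_k$ in $\ell$, contradicting \eqref{eqQ}.

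Let $J_0$ be the set of $k$ with $f_k\equiv0$, and let $J_1$ be the set of the other $k$. For $k\in J_0$ and $l\in J_1$ the equations give
\[
\gamma_{kl}=0,\qquad w_k\cdot p=0,\qquad w_k\cdot w_l=0.
\]
If $J_a$ is nonempty, then some $w_k$ with $k\in J_a$ is nonzero. Otherwise $\C^{J_a}$ would be an orthogonal summand of the limiting system, and $S$ would be decomposable by \eqref{eqG}. In particular $p\not\equiv0$: if $p\equiv0$, then $J_1\neq\emptyset$ and $w_l=0$ for all $l\in J_1$.

\emph{Step 3: the orders.} Suppose that $J_0\ne\emptyset$. At a generic point $w_k\in p^\perp$ for $k\in J_0$ and $w_l\in\C p$ for $l\in J_1$. So $p$ is an eigenvector of $B$. It is not isotropic, by Step 2, so $B=0$. Let $\iota_0$ be $1$ on $\C p\oplus\C^{J_1}$ and $-1$ on the orthogonal complement.

Suppose instead that $J_0=\emptyset$ but that $\psi_1$ or $\psi_2$ has order greater than $-m$. Then $p$ stays in a fixed line, and so do all the $w_k$. If $m\ne0$ this is an eigenline of $B$, which is isotropic and so impossible. Hence $B=0$ and the line is a coordinate axis. Let $\iota_0$ be the reflection in the other axis of $\C^2$.

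In both cases $S_{12}=0$, and $\iota_0$ is an orthogonal involution commuting with $U^0$ and $V^0$. It acts on the solutions and commutes with $T$ and the $T_k$. So it takes $\varphi_k$ to $\pm\varphi_k$. It also preserves the span of $\varphi_1,\varphi_2$, which consists of the solutions with exponent $-1/2$ at $c$. There it acts as it does on their leading coefficients in $\C^2$, that is, as a reflection.

The same formulae define an isometric involution $\iota$ of $H$, preserving $N$. Each vector $(G_{1k},G_{2k})$ lies on an eigenline of the reflection. These are integer vectors of norm at most $2$, not all zero, so the eigenlines are the axes or the diagonals. In the first case $S$ would be decomposable. So $\pm\iota$ exchanges $y_1$ and $y_2$, and the pair splits.
\end{proof}

\section{Three obstructions}\label{secObstructions}

A \emph{square} is a tuple of four roots generating $D_4$ whose product of reflections has eigenvalues $i,i,-i,-i$. This is Carter's class $D_4(a_1)$, consisting of the signed permutations with two negative $2$-cycles.

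\begin{prop}\label{propSquare}
If a complete indecomposable tuple begins with a square, then after Hurwitz moves within the square some adjacent pair of the square splits.
\end{prop}
\begin{proof}
First let the tuple be a square. We claim that at some collision the orders of the $\psi_i$ differ from $(-m,-m,0,0)$. Suppose not. As $G$ is positive definite, $\rho(\Gamma)$ is finite, so $\psi$ is algebraic on a finite cover of $\conf_4$. Let $m_{ij}$ be the mean over the sheets of the exponent $m\in\{0,1/6\}$ along $u_i=u_j$.

The product of $\psi_1\psi_2\psi_3\psi_4$ over all the sheets is a unit on $\conf_4$, hence a monomial in the $u_i-u_j$. Comparing degrees gives $4\mu=-2\sum_{i<j}m_{ij}$. The mean of $V_{ij}^2$ is a rational function of degree zero with poles of order at most $1/3$. So it is constant, equal to its value $-m_{ij}/6$ on $u_i=u_j$. Thus
\[
\tr V^2=-2\sum_{i<j}V_{ij}^2=-\tfrac23\mu,
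\]
which is Hertling's variance identity. On the other hand, the monodromy of \eqref{eqFuchs} at infinity shows that the eigenvalues $\pm\mu,\pm\mu'$ of $V$ lie in $\frac14+\frac12\Z$. So $\tr V^2\ge2\mu^2+\frac18\ge|\mu|>0$, a contradiction.

In general, apply the claim to the limit of $\psi$ constructed in Proposition \ref{propHeredity}. The order of a component of $\psi$ at a collision inside the square is a winding number, so it is unchanged in the limit. The conclusion follows from Proposition \ref{propPair}. The Hurwitz moves among the remaining roots used in the construction do not affect Definition \ref{defSplit}, because the eigenspaces of $\iota$ are orthogonal.
\end{proof}

Write $ab^\pm=e_a\pm e_b$, and regard this root as an edge joining the sheets $a$ and $b$. If a pair $(ab^+,ab^-)$ splits, then $e_a$ and $e_b$ lie in opposite eigenspaces of $\iota$ on $H/\rad$. Every other edge is an eigenvector. So an edge meeting a sheet in one eigenspace lies in that eigenspace, together with its other end. In particular:
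\begin{equation}\label{eqSeparate}
\text{deleting a split pair $(ab^+,ab^-)$ disconnects $a$ from $b$.}
\end{equation}

The other two obstructions are the tuples
\begin{align*}
\mathbf a&=(t,t,t,t,t)&&\text{in }A_1,\\
\mathbf d&=(23^-,34^+,34^-,45^-,45^-,56^+,56^-,12^+,12^-,23^-)&&\text{in }D_6.
\end{align*}
In both cases the product of the reflections is $-1$ and $\dim\rad=4$. The radical is the first homology of a curve of genus two, namely $C$ for $\mathbf a$ and $\tilde C$ for $\mathbf d$, and $\rho$ acts on it by monodromy. The image has finite index in $\Sp_4(\Z)$. For $\mathbf a$ this is A'Campo's theorem \cite{acampo}. For $\mathbf d$ it holds because rational functions with six simple poles map onto the moduli space of six points on $\PP^1$, with connected fibres.

\begin{lem}\label{lemKernel}
For a Frobenius manifold with tuple $\mathbf a$ or $\mathbf d$ we have $\dim N=2$.
\end{lem}
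\begin{proof}
The solutions orthogonal to all the $\varphi_j$ form a space of dimension $\dim N$ containing $\rad/N$. So $\dim N\ge2$. These solutions are single valued, hence polynomial. The leading coefficient of one of degree $k$ is an eigenvector of $V$ with eigenvalue $-k-1/2$. The monodromy at infinity has eigenvalue $1$ with multiplicity four, so exactly four eigenvalues of $V$ lie in $\frac12+\Z$. By skew-symmetry two are negative. So $\dim N\le2$.
\end{proof}

\begin{prop}\label{propD}
The tuple $\mathbf d$ is not complete.
\end{prop}
\begin{proof}
It begins with a square. If an adjacent pair $(\alpha,\beta)$ splits, then $(\alpha+\beta)/2$ is a weight of norm one, so the pair has the form $(ab^+,ab^-)$. For a pair in the square, the other two edges of the square are then $23$ and $45$. So the remaining edges form two components, each with three sheets and four edges. Each eigenspace of $\iota$ has dimension five and meets $\rad$ in a plane. Only finitely many $\iota$ are possible.

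Apply Proposition \ref{propSquare} to each $g^*\psi$. Every plane $\rho(g)N$ is then preserved by one of these involutions. By Zariski density, a single one preserves the whole $\Sp_4(\C)$-orbit of $N$. Every line in $\rad$ is an intersection of planes in this orbit, so $\iota$ is scalar on $\rad$. This is a contradiction.
\end{proof}

For $\mathbf a$ we use a consequence of superrigidity \cite{margulis}: a complex representation of dimension at most two of a finite index subgroup of $\Sp_4(\Z)$ has finite image.

\begin{prop}\label{propA}
The tuple $\mathbf a$ is not complete.
\end{prop}
\begin{proof}
Suppose that it is. The space $H$ is the sum of $\rad$ and an invariant line, on which $\Gamma$ acts by signs. After shrinking $\Gamma$ we may assume that $\rho(\Gamma)$ is a finite index subgroup of $\Sp_4(\Z)$, and that its Zariski closure in $GL(\W)$ is connected. The nowhere vanishing sections form a $\Gamma$-invariant subset $\mathcal Z\subset\PP(\W)$, which is compact by Hurwitz's theorem.

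\emph{Step 1: a uniform estimate.} Near a generic point of a collision of two coordinates we claim that
\begin{equation}\label{eqUniform}
\log|f|=\ord(f)\Re s+O(\log|s|),\qquad\Re s\le s_0\ll0.
\end{equation}
The estimate is uniform for $f$ of unit norm with $[f]\in\mathcal Z$, and locally uniform in the other variables.

A translation $s\mapsto s+2\pi iq$ acts unipotently on $\W$, so its powers change norms at most polynomially. Together with the compactness of $\mathcal Z$, this gives \eqref{eqUniform} on the line $\Re s=s_0$. For each $f$ the harmonic function $\log|f|-\ord(f)\Re s$ is bounded above by $O(\log|s|)$, and by \eqref{eqLeading} it is $O(\log|s|)$ on the real axis. By the Herglotz representation it is the Poisson integral of its boundary values. This proves \eqref{eqUniform}. The order takes finitely many values on $\W$, so \eqref{eqUniform} implies that it is locally constant on $\mathcal Z$.

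\emph{Step 2: a minimal set.} Consider the closure of the $\Gamma$-orbit of
\[
([\tau_0],[\tau_1:\dots:\tau_5])\in\PP(\W)\times\PP(\W^5).
\]
Given a convergent sequence in the orbit, pass to a subsequence along which each $[\tau_i]$ converges in $\mathcal Z$. By \eqref{eqSquare} we may assume that $V$ converges too. Its limit has the same matrix $G$, so it is not block diagonal. By \eqref{eqDE}, no component of the limit of $\psi$ vanishes identically. Thus every point of the closure is a complete solution with tuple $\mathbf a$, up to a scalar. Let $\K$ be a minimal closed invariant subset.

The Zariski closure of $\K$ is irreducible. At a given collision, the set of points of $\K$ where $\ord(\tau_i)$ is not minimal is open in $\K$. It is cut out by linear equations which do not hold on all of $\K$. If it were nonempty, finitely many of its translates would cover $\K$, contradicting irreducibility. So the orders are constant on $\K$.

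\emph{Step 3: the ratios are invariant.} The functions
\[
h_{ij}=\max_{\psi\in\K}\log|\psi_i/\psi_j|
\]
are continuous and plurisubharmonic on $X/\Gamma$, and invariant under scaling. By Steps 1 and 2, $h_{ij}+h_{ji}$ is $O(\log\log(1/|x|))$ at generic collisions. So its maximum over the fibres of $X/\Gamma\to\conf_5$ extends plurisubharmonically across the generic points of the diagonals, and then to $\C^5$. Being invariant under scaling, the extension is constant. By the maximum principle $h_{ij}+h_{ji}$ is constant, so $h_{ij}$ is pluriharmonic.

A solution which attains the maximum $h_{ij}$ at one point therefore attains it everywhere. Such solutions form a nonempty closed invariant subset, hence all of $\K$. Fix $\psi\in\K$. Then $\Gamma$ acts on each $\psi_i/\psi_j$ by a character of $\rho(\Gamma)$. Shrinking $\Gamma$, we obtain $g^*\psi=r_g\psi$ for scalar functions $r_g$.

\emph{Step 4: conclusion.} Let $t$ be a primitive of the closed form $\sum\psi_j^2du_j$. Suppose that $r\psi$ also solves \eqref{eqDE}. Symmetry of its coefficients gives $d\log r=\kappa\,dt$ for some function $\kappa$, and the coefficients are $\gamma_{ij}+\kappa\psi_i\psi_j$. The second equation in \eqref{eqDE} gives $d\kappa=\kappa^2dt$. So $\kappa/r$ is constant, and $1/r$ is an affine function of $t$.

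Hence the translates of $1/\psi_1$ span a representation of $\rho(\Gamma)$ of dimension at most two. A subgroup of finite index therefore fixes $\psi$, and so preserves $N$. But it acts irreducibly on $\rad$, contradicting Lemma \ref{lemKernel}.
\end{proof}

\section{Examples}\label{secExamples}

We now show that every tuple in Theorem \ref{thmList} is complete.

We use Dubrovin's construction on Hurwitz spaces \cite[Lecture 5]{dubrovin}. Let $f$ be a meromorphic function on a compact curve with a choice of $A$-cycles. Suppose that its finite critical points $p_i$ are simple, with values $u_i$. Let $\omega$ be a normalised holomorphic differential or, in genus zero, the differential $dz$ of a coordinate with $f\sim z^k$ at a pole. Then
\[
\psi_i^2=\operatorname{Res}_{p_i}\omega^2/df
\]
solves \eqref{eqDE}. The $\psi_i$ and $\gamma_{ij}$ are holomorphic on the marked Hurwitz space, even where critical values coincide. The matrix $G$ is the Gram matrix of the vanishing cycles \cite{shramchenko}. By the Riemann existence theorem the cover deforms along every path in $\conf_n$. So the solution is complete if $\omega$ never vanishes at a $p_i$.

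\begin{exm}
In case (i), $\omega$ is $dz$ on $\PP^1$ or on an elliptic curve. It has no zeros.
\end{exm}

In type $D$ we apply the construction to $\tilde C$. We choose the span of the $A$-cycles to be invariant under the involution, and $\omega$ to be anti-invariant. The critical points come in pairs $i,\bar\imath$. On the locus $u_i=u_{\bar\imath}$ we have $\psi_{\bar\imath}=-\psi_i$, and the $\psi_i$ solve \eqref{eqDE} with coefficients $\gamma_{ij}-\gamma_{i\bar\jmath}$. The system \eqref{eqFuchs} is the anti-invariant part of the one for $\tilde C$, so it has the required tuple of roots.

\begin{exm}
In case (ii), $\tilde C$ is $\PP^1$ or an elliptic curve, and the involution is $z\mapsto-z$. Again we take $\omega=dz$.
\end{exm}

\begin{exm}
In case (iv), $C$ has genus one and $f$ has two double poles, which are the branch points of $\tilde C$. Write $C$ as $w^2=Q(z)$, with $Q$ a quartic and the two poles at $z=\infty$. Then $f=aw+q(z)$ with $\deg q\le2$. The curve $\tilde C$ is obtained by adjoining $\sqrt{z-z_0}$ for a root $z_0$ of $Q$, and $\omega$ is a multiple of $\sqrt{z-z_0}\,dz/w$.

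This differential does vanish, exactly over $(z_0,0)$. That point is critical for $f$ only if $a=0$. But then $f$ factors through $z$, and does not have six distinct critical values. So $\omega$ never vanishes at a critical point over $\conf_6$.
\end{exm}

\begin{exm}
Saito's primitive form \cite{saito} gives a Frobenius structure on the global unfolding $\C^{n-1}\times\mathbb H$ of each simple elliptic hypersurface singularity. Its map to the space of critical values is a covering where these are distinct, and its tuple is $(t,t,\text{arms})$ with $(p,q,r)=(3,3,3)$, $(2,4,4)$ or $(2,3,6)$; see \cite{jaworski,hr}. So these three tuples are complete. The other tuples in case (iii) are subtuples of them, and Proposition \ref{propHeredity} applies.
\end{exm}

\section{Tuples of roots}\label{secTuples}

We need the following facts about tuples in simply laced root systems.
\begin{enumerate}
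\item[(H1)] A linearly dependent tuple is equivalent to one of the form $(t,t,\dots)$ \cite{lr,carter}.
\item[(H2)] The tuple $(t,t,\tau)$ is equivalent to $(wt,wt,\tau)$ for every $w$ in the reflection group generated by $\tau$. Indeed, the pair can pass a root $\alpha$ without changing it, while being either reflected in $\alpha$ or left unchanged.
\item[(H3)] The independent tuples which generate a given root system and have a given product form one Hurwitz orbit \cite{bgrw}. Such a tuple is equivalent to a system of simple roots or has a square as a subtuple, since every Carter diagram $D_k(a_i)$, $E_k(a_i)$ contains a $4$-cycle \cite{carter}.
\item[(H4)] A set of roots generating a root lattice contains a basis of it \cite{bh}.
\item[(H5)] The transitive tuples of transpositions with a given length and product form one Hurwitz orbit \cite{kluitmann}.
\end{enumerate}

\begin{lem}\label{lemMakeSquare}
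Let $\tau$ be a triple generating $A_3$, and suppose that $t$ and $\tau$ generate $D_4$. Then $(t,t,\tau)$ is equivalent to $(t',t',\tau)$ with $(t',\tau)$ a square.
\end{lem}
\begin{proof}
In suitable coordinates $\tau$ has product $(1234)$ and $t=\pm ab^+$. By (H2) we may take $t'=13^+$.
\end{proof}

\begin{lem}\label{lemTypeE}
A tuple generating $E_6$, $E_7$ or $E_8$ with no square as a subtuple belongs to case (iii).
\end{lem}
\begin{proof}
By (H3) and (H1) we may assume that the tuple is $(t,t,\tau)$. Let $\tau_j$ be the blocks of $\tau$, generating root systems $R_j$. By (H4) and (H3) we may assume that $\tau_j$ contains a system of simple roots of $R_j$. By (H2) and Lemma \ref{lemMakeSquare}, no conjugate of $t$ under the Weyl group of $R_j$ generates $D_4$ with an $A_3$ subdiagram.

If $t\in R_j$, then $R_j$ is the whole root system and such a conjugate exists. So $t\notin R_j$, and $t$ defines a nonzero minuscule weight of $R_j$. After conjugation $t$ is joined to a single, minuscule, vertex. If $R_j$ has a branch vertex, reflecting $t$ successively along the branch gives a conjugate joined to the branch vertex and not to its other two neighbours. This is excluded. So is an interior vertex in type $A$. Hence each $R_j$ has type $A$, and $t$ is joined to an end. The resulting star is positive semidefinite and generates a system of type $E$, so it is one of the six listed.

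Finally suppose that some $\tau_j$ is dependent, so equivalent to $(t',t',\dots)$. Conjugate $t$ by the Weyl group of $R_j$ so that $(t,t')\ne0$. Then $t$ and its neighbours on the other two arms form a triple of type $A_3$, which generates $D_4$ with $t'$. Lemma \ref{lemMakeSquare} gives a square. So each $\tau_j$ is just an arm.
\end{proof}

\begin{lem}\label{lemGenus}
Suppose that a tuple generates $D_k$, $k\ge4$, and that $C$ has positive genus. Then it is equivalent to a tuple beginning with a square $(ab^+,ab^-,ac^\pm,bd^\pm)$, in which the edges after the first two connect all the sheets.
\end{lem}
\begin{proof}
By (H5) we may assume that the first two roots lie over the same edge and that the others, $\tau$, connect the sheets.

Suppose that the first two roots are equal to $t$. After changing signs of coordinates, a spanning tree in $\tau$ generates the standard $A_{k-1}$. Either $t\notin A_{k-1}$, or $\tau$ generates $D_k$ and we can arrange this by (H2). After a permutation, $t$ generates $D_4$ with three edges of the tree. Apply Lemma \ref{lemMakeSquare} and (H3) to these five roots. They become equivalent to five roots containing an adjacent pair $(ab^+,ab^-)$. The other three transpositions have a $4$-cycle as product, so they connect the same four sheets.

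So we may assume that the first two roots are $ab^+,ab^-$. A spanning tree in $\tau$ has a $k$-cycle as product. Choose distinct neighbours $c$ of $a$ and $d$ of $b$ in this cycle, outside $\{a,b\}$. Hurwitz moves make the tree begin with $ac$ and $bd$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmList}]
Sufficiency was shown in Section \ref{secExamples}. Conversely, Corollary \ref{corPositive} attaches a tuple of roots to a complete Frobenius manifold. By Propositions \ref{propHeredity}, \ref{propD} and \ref{propA}, neither $\mathbf a$ nor $\mathbf d$ is a subtuple.

\emph{Type $A$.} If $C$ has genus at least two, (H5) gives five equal roots, that is, the subtuple $\mathbf a$.

\emph{Type $E$.} If a pair $(\alpha,\beta)$ splits, then $(\alpha+\beta)/2$ is a weight of norm one. There is no such weight in type $E$. By Proposition \ref{propSquare} there is no square, and Lemma \ref{lemTypeE} applies.

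\emph{Type $D$, genus zero.} The rational functions with prescribed orders of poles and a prescribed subset of branch poles form an irreducible variety. So the tuple is determined, up to equivalence, by the signed cycle type of its product. The negative cycles correspond to the branch points of $\tilde C$, and their number is even and positive.

Every type with at least six negative cycles is obtained by appending roots to $\mathbf d$, using the following operations, which preserve the genus. A repeated edge to a new sheet adds a positive cycle. Following it by a pair $(ab^+,ab^-)$ from that sheet to another new one adds two negative cycles instead. A single edge to a new sheet lengthens a cycle. As $\mathbf d$ is not a subtuple, we are in case (ii).

\emph{Type $D$, positive genus.} Take the square given by Lemma \ref{lemGenus}, and apply Proposition \ref{propSquare}. If $k\ge5$ the only weights of norm one are the $\pm e_a$, so the two roots of the split pair lie over the same edge. The other two edges of the square have product $(ac)(bd)$, so they are still $ac$ and $bd$. The remaining graph is connected, contradicting \eqref{eqSeparate}.

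Let $k=4$. Whenever the tuple begins with a square, triality lets us write its split pair as $(ab^+,ab^-)$. By \eqref{eqSeparate} all the other roots are then among $ac^\pm,bd^\pm$, for a suitable labelling of $c,d$. In particular the roots after a square are always pairwise proportional or orthogonal. Since $C$ has positive genus, we may assume that it does so in these coordinates too, as otherwise the previous case applies. So at least three roots lie over one of the edges $ac,bd$, and two of them are equal up to sign. Thus the tuple is equivalent to $(\text{square},t,t,\tau)$. By (H2) we can replace $t$ by any root, so $\tau$ is empty. This is case (iv).
\end{proof}

\section{Stability conditions and completeness}\label{secStab}

Our convention is that an exceptional collection $\bE=(E_1,\dots,E_n)$ has $\Hom^\bullet(E_j,E_i)=0$ for $i<j$. For a semistable object we write $\log Z=\log|Z|+i\pi\phi$.

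Recall that objects $A_1,\dots,A_n$ generating $\D$, with $\Hom^{<0}(A_i,A_j)=0$ and $\Hom(A_i,A_j)=\delta_{ij}\C$, are the simple objects of a finite heart \cite{ky}. Prescribe values of $\log Z(A_i)$ with imaginary parts in an open interval of length $\pi$. Then there is a unique stability condition in which the $A_i$ are semistable with these values, and it depends continuously on them. Applied to shifts of a full exceptional collection, as in \cite{macri}, this gives for $A\gg0$ an open embedding $w\mapsto\sigma_\bE(w)$ of the tube
\[
\{w\in\C^n:\Im(w_{j+1}-w_j)>A\text{ for all }j\}
\]
in $\stab(\D)$, with $\log Z(E_j)=w_j$. We first join the tubes of adjacent collections.

\begin{lem}\label{lemBridge}
Fix $j$. For $A\gg0$ the map $\sigma_\bE$ extends continuously, with $Z(E_i)=e^{w_i}$, to the region
\[
\Re(w_{j+1}-w_j)>A,\qquad\Im(w_l-w_i)>A\quad\text{for }i<l,\ (i,l)\ne(j,j+1).
\]
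For $\Im(w_j-w_{j+1})\gg0$ it lies in the tube of $(\dots,L_{E_j}E_{j+1},E_j,\dots)$, with coordinates $(\dots,w_{j+1}+O(1),w_j,\dots)$. The analogous statement holds for $\Re(w_j-w_{j+1})>A$ and the right mutation.
\end{lem}
\begin{proof}
Put $E=E_j$, $F=E_{j+1}$, $H^p=\Hom^p(E,F)$ and
\[
F_k=\operatorname{Cone}\Big(\bigoplus_{p\le k}H^p\otimes E[-p]\to F\Big).
\]
Thus $F_k=F$ for $k\ll0$ and $F_k=L_EF$ for $k\gg0$. The defining triangle gives
\[
\Hom^{\le0}(E[-k],F_k)=\Hom^{\le0}(F_k,E[-k])=0,\qquad\Hom^{\le0}(F_k,F_k)=\C.
\]
For large $A$ each $Z(F_k)$ has a logarithm within $\pi/8$ of $w_{j+1}$. On the open set $|\Im(w_j-w_{j+1})/\pi-k|<3/4$, define a stability condition $\sigma_k$ using the simple objects $E[-k]$, $F_k$ and the appropriate shifts of the other $E_i$.

These open sets cover the region. On the overlap of the sets for $k$ and $k+1$, the phase of $E[-k]$ exceeds that of $F_k$. In the heart of $\sigma_k$ there is an exact sequence
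\[
0\to F_k\to F_{k+1}\to H^{k+1}\otimes E[-k]\to0.
\]
Since $\Hom(E[-k],F_{k+1})=0$, every nonzero subobject of $F_{k+1}$ contains $F_k$. So $F_{k+1}$ is $\sigma_k$-stable, and $\sigma_k=\sigma_{k+1}$ by uniqueness. The last statement follows by passing to the opposite category.
\end{proof}

Now fix a compatible Frobenius structure, defined on a cover of degree $m$. Continue its germ at the initial point of the trajectory in (F2) to $X\setminus\Theta$. By (F1), the map $\alpha\mapsto Z(\alpha)$ identifies $K(\D)\otimes\C$ with $H$. So $X\setminus\Theta$ and $M$ both map locally biholomorphically to $\Hom(K(\D),\C)$. Let $\G$ be the component of their fibre product which contains the trajectory. Then
\begin{equation}\label{eqFinite}
\text{each fibre of $\G\to M$ gives at most $m$ sets $\{u_1,\dots,u_n\}$.}
\end{equation}
Indeed, the part of $\G$ over $M\setminus\Sigma$ is connected. By analytic continuation, on this part the $u_i$ are the canonical coordinates of one of the $m$ branches. The bound extends over $\Sigma$ because $\G\to M$ is open.

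We say that $\bE$ is \emph{attached} to a chamber $\ch$ if there are a ball $B\subset\ch\setminus\Theta$ and, for all large real $r$, holomorphic maps $w^r\colon B\to\C^n$ such that
\[
(ru,\sigma_\bE(w^r(u)))\in\G,\qquad w^r(u)/r\to u\text{ uniformly}.
\]
Maps with the second property are eventually injective on any smaller ball, and their images contain $r$ times any smaller ball.

\begin{lem}\label{lemAttached}
If $\bE$ is attached to $\ch$, then $Z(E_j)=\kappa_jy_j$ for nonzero constants $\kappa_j$, and $\ch\cap\Theta=\emptyset$.
\end{lem}
\begin{proof}
Write $y_j=\sum_kb_{jk}Z(E_k)$. Compare growth rates at a point $u^0\in B$ with distinct real parts. We find that $b_{jj}\ne0$, and that $\Re u^0_k<\Re u^0_j$ whenever $k\ne j$ and $b_{jk}\ne0$. These inequalities define a convex open set $\ch^0\subset\ch$. On $\ch^0\setminus\Theta$ we have $b_{jj}Z(E_j)\sim y_j$ at $ru$ as $r\to\infty$. So by \eqref{eqAsymp} the maps $w^r$ continue, with their properties, along any path in $\ch^0\setminus\Theta$.

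Suppose that $(b_{jk})$ is not diagonal. Then $\ch^0$ has a facet $\Re u_k=\Re u_j$ inside $\ch$, with $b_{jk}\ne0$. Choose a generic point $u^*\notin\Theta$ on it, and put $h_i(w)=\sum_lb_{il}e^{w_l}$. For $w/r$ near $u^*$ we have
\[
e^{-w_i}h_i=b_{ii}+o(1)\quad(i\ne j),\qquad e^{-w_j}h_j=b_{jj}+b_{jk}e^{w_k-w_j}+o(1).
\]
Start at $w=w^r(u^*+\varepsilon e_j)$, with $\varepsilon>0$ small, and vary only $w_j$. First change $\Im w_j$ by at most $2\pi$, to make $b_{jk}e^{w_k-w_j}/b_{jj}$ positive. Then decrease $\Re w_j$ to $\Re w_k$. Finally go $m$ times around a loop of fixed shape which encloses exactly one zero of $b_{jj}+b_{jk}e^{w_k-w_j}$.

Along this path $\log h(w)-w$ changes by $O(1)$. So for large $r$ we can solve $\log y(ru)=\log h(w)$ continuously for $u$ near $u^*$, and the points $(ru,\sigma_\bE(w))$ stay in $\G$. Each turn adds $2\pi i$ to $\log h_j$. We obtain $m+1$ distinct points of $\ch$ over one stability condition, contradicting \eqref{eqFinite}. So $(b_{jk})$ is diagonal and $\ch^0=\ch$.

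If $\Theta$ meets $\ch$, there is a loop in $\ch\setminus\Theta$ along which the $\psi_j$ have a nonzero vector $\nu\in\Z^n$ of winding numbers. Continuing $l$ times around it replaces $w^r$ by $w^r+2\pi il\nu$. For large $r$ and $l=0,\dots,m$, solve
\[
w^r(u)+2\pi il\nu=w^r(u^0)
\]
with $u\in B$. The solutions are distinct, again contradicting \eqref{eqFinite}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmStab}]
The trajectory in (F2) is a ray $ru^0$ in a chamber $\ch$, and it eventually lies in the tube of $\bE$. Along it $Z(E_j)$ is asymptotic to a multiple of a single period $y_{k(j)}$. Hence $\pi\phi(E_j)=r\Im u^0_{k(j)}+\Im\mu\log r+O(1)$. The divergence of the phase differences forces $k(j)=j$. The same terms dominate near $u^0$, so $\bE$ is attached to $\ch$.

Let $u^*\notin\Theta$ be a generic point on a wall of $\ch$. Points near $u^*$ are small rotations of points of $\ch$, so \eqref{eqAsymp} holds there for real $\zeta$. By Lemma \ref{lemAttached} the maps $w^r$ continue to a ball around $u^*$. By Lemma \ref{lemBridge}, so does the lift to $\G$. Therefore the mutated collection is attached to the adjacent chamber.

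By induction every chamber has an attached collection, obtained by the corresponding mutations. So $\Theta$ meets no chamber. As $\Theta$ is invariant under rotations, it is empty.

It remains to identify $S$. Put $\chi=\chi(E_j,E_{j+1})$. The left and right mutations have classes $[E_{j+1}]-\chi[E_j]$ and $[E_j]-\chi[E_{j+1}]$. Apply Lemma \ref{lemAttached} in the two adjacent chambers and compare with \eqref{eqMutation}. We obtain
\[
S_{j,j+1}\kappa_{j+1}=\chi\kappa_j,\qquad S_{j,j+1}\kappa_j=\chi\kappa_{j+1}.
\]
Any two indices can be made adjacent, so the same relations hold for all pairs. Thus $\kappa_i=\pm\kappa_j$ on each block, and $S_{ij}=\chi(E_i,E_j)$ for suitable signs of the $\psi_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corIntro}]
For a connected acyclic quiver all the full exceptional collections are related by mutations and shifts \cite{cb}. So their Gram matrices are indecomposable. In the wild case the symmetrised Euler form is indefinite, and Theorem \ref{thmStab} applies.

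Now suppose that a variety of dimension $d\ge2$ has a compatible Frobenius structure. The Serre operator on its Grothendieck group $K$ is $(-1)^d$ times a unipotent operator. A block of size two whose entry exceeds $2$ in absolute value would give an eigenvalue off the unit circle. So by Corollary \ref{corPositive} the symmetrised Euler form is positive semidefinite.

Tensoring by a line bundle $L$ is a unipotent isometry, so $(L-1)K\subset\rad$. Here $\rad$ is the kernel of $1+(-1)^d\omega$, with $\omega$ the canonical bundle. If $d$ is even then $\rad=0$, which is absurd for ample $L$. If $d$ is odd then $(\omega-1)(L-1)=0$ for all $L$. This gives $c_1h^{d-1}=c_1^2h^{d-2}=0$ for an ample class $h$. By the Hodge index theorem $c_1$ is numerically trivial. The Euler form is then skew-symmetric, so there is no exceptional object, a contradiction.
\end{proof}

\end{document}
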